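\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Qb}{\bar{\mathbf{Q}}}
\newcommand{\ord}{\mathrm{ord}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}

\title{Algebraic points on invariant analytic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact piece of analytic curve, complex or $p$-adic, which is invariant under a rational map defined over a number field carries $O((\log H)^2)$ points of bounded degree and height at most $H$, apart from those on periodic or contracted algebraic curves. No growth condition and no zero estimate is needed. We deduce this bound for the graphs of Poincar\'e, Koenigs and Siegel linearizations and of Fatou coordinates. We also show that an orbit of an endomorphism of a quasi-projective variety has only polylogarithmically many points of height at most $H$, unless it lies on finitely many curves.
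\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The work of Bombieri and Pila \cite{BP}, later extended to higher dimensions by Pila and Wilkie \cite{PW}, established that transcendental sets carry few rational points. Let $f$ be a transcendental function which is analytic around a closed disc, and let $N_f(B)$ be the number of rational points of logarithmic height at most $B$ on the graph of $f$ over this disc. Then, for every $\varepsilon>0$,
\begin{equation}\label{eq:BP}
    N_f(B) \ll_{f,\varepsilon} e^{\varepsilon B}.
\end{equation}
Surroca \cite{Surroca} showed that \eqref{eq:BP} cannot be improved in general. She also proved that every such $f$ satisfies the much stronger estimate
\begin{equation}\label{eq:Surroca}
    N_f(B) \ll_f B^2
\end{equation}
along {\em some} unbounded sequence of values of $B$.

For functions of natural origin, one expects a polynomial bound in $B$ to hold for {\em all} $B\geq 1$. The best known form of this expectation is Wilkie's conjecture, proved by Binyamini--Novikov--Zak \cite{BNZ}. In the case of curves the usual strategy has two steps. One first shows that the points to be counted lie on an algebraic curve of degree $O(B)$, which is true for any $f$. One then bounds the number of intersections of this curve with the graph. The second step is a {\em zero estimate}, and it needs specific information about $f$. Such information has been drawn from differential equations, as in \cite{Binyamini}, or from the growth of $f$, as in the results of Masser on the zeta function \cite{Masser}, of Besson on the gamma function \cite{Besson}, and of Boxall--Jones on entire functions of finite order and positive lower order \cite{BJ}.

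Algebraic dynamics produces many transcendental curves for which neither kind of information is at hand. The linearizing map of a Siegel disc, for instance, is only given by a functional equation
\begin{equation}\label{eq:Schroeder}
    f(\lambda z) = \varphi(f(z)),
\end{equation}
with $\varphi$ a rational function. This equation says that the graph of $f$ is invariant under $(z,w)\mapsto(\lambda z,\varphi(w))$. Stable curves of saddle points, and the $p$-adic arcs which interpolate orbits, are invariant under algebraic maps in the same way. As far as we know, it has remained open whether invariance alone forces a polynomial bound in $B$.

The aim of this note is to show that it does, with the same exponent as in \eqref{eq:Surroca}, in any ambient dimension and at any place. Let $\C_v$ be $\C$ or $\C_p$. By an {\em analytic arc} we mean the image in $\P^M(\C_v)$ of a closed disc under a map which is analytic on a larger disc. An irreducible algebraic curve is {\em exceptional} for a rational map $\Phi$ if it is periodic under $\Phi$ or contracted by $\Phi$ to a point.

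\begin{theorem*}
Let $\Gamma\subset \P^M(\C_v)$ be an analytic arc, and let $\Phi$ be a rational self-map of $\P^M$ defined over a number field $K$. There is a constant $C$ with the following property. For $d\geq 1$ and $B\geq 1+\log d$, consider the algebraic points $P\in\Gamma$ of degree at most $d$ and height at most $B$ such that $\Phi(P)\in\Gamma$. With at most
\[
    C\,d^4B^2
\]
exceptions, they all lie on the $K$-conjugates of a single exceptional curve.
\end{theorem*}

A slightly more precise statement is Theorem \ref{thm:main} below. The exceptional curves are usually easy to control, and we obtain the bound $O(d^4B^2)$ for the whole count on compact pieces of the graph of a non-constant solution of $f\circ\varphi_1=\varphi_2\circ f$, whenever $\varphi_1,\varphi_2\in\Qb(z)$ are non-constant and have different degrees (see Corollary \ref{cor:linearization}).

The method also applies to a question in which no transcendental function is visible. Let $\Phi$ be an endomorphism of a quasi-projective variety $X$ over $\Qb$, and let $x\in X(\Qb)$ be a point whose orbit is not contained in a finite union of curves. We prove in Theorem \ref{thm:orbits} that
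\begin{equation}\label{eq:orbits-intro}
    \#\{n\geq 0:\ h(\Phi^n(x))\leq B\} \ll B^2\log B \qquad (B\geq 2),
\end{equation}
and that the logarithm can be removed if $X$ is smooth and $\Phi$ is \'etale. In particular, $h(\Phi^n(x))\geq \sqrt n/\log n$ for all $n$ outside a set of density zero. The best general lower bound that we know of has order $\log n$. It comes from the work of Bell--Hu--Satriano \cite{BHS} on the height gap conjectures of Bell--Ghioca--Satriano \cite{BGS}, which concerns the wider setting of rational maps and of values of rational functions along orbits. No hypothesis on the dynamical degree of $\Phi$ is made in \eqref{eq:orbits-intro}, and the exponent $2$ cannot be replaced by any number smaller than $1$. We do not know the optimal exponent.

Several earlier ideas enter our argument. The auxiliary forms are constructed by Schneider's method, much as in \cite{Surroca} and \cite[Proposition 2]{Masser}. Passing from a small polynomial to a small irreducible factor goes back to Gelfond \cite{Gelfond}. The principle that failure of a zero estimate produces an invariant subvariety is familiar from Masser--W\"ustholz \cite{MW}. The $p$-adic interpolation of orbits is due to Bell--Ghioca--Tucker \cite{BGT} in the \'etale case. We follow Poonen's proof \cite{Poonen}, and an approximate version for ramified maps is discussed in \cite[Chapter 11]{BGTbook}. The closest counting results are those of Boxall--Jones--Schmidt \cite{BJS}, who treat functions on a disc subject to growth conditions or to arithmetic conditions on their Taylor coefficients, and apply them to polynomial dynamics. The point that is specific to this note is that the algebraic points of an analytic arc, if there are many of them, concentrate on {\em one} algebraic curve irreducible over $\Q$. Its uniqueness forces $\Phi$ to preserve or contract it, and this takes the place of the zero estimate.

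The paper is organized as follows. Section \ref{sec:auxiliary} collects some Diophantine and geometric lemmas. In Section \ref{sec:rigid} we isolate the one property of analytic arcs that we use, which we call rigidity, and study its algebraic consequences. Section \ref{sec:padic} shows that suitable pieces of orbits are rigid as well. The counting theorems are proved in Section \ref{sec:counting}.

\subsection{Notation}

We fix an embedding of $\Qb$ in $\C_v$, and write $|\cdot|$ for the usual absolute value on $\C_v$ and $\Delta_R=\{t\in\C_v:|t|\leq R\}$. We always assume $M\geq 2$. An analytic arc is a set $\Gamma=\gamma(\Delta_1)$, where $\gamma=(f_0:\dots:f_M)$ and the $f_i$ are analytic on $\Delta_R$ for some $R>1$ and have no common zero in $\Delta_1$.

The degree of $P\in\P^M(\Qb)$ is $[\Q(P):\Q]$, and $h(P)$ is its absolute logarithmic Weil height. For an integer $d\geq1$ and a real number $B\geq 1$, we denote by $\P^M(d,B)$ the finite set of points of degree at most $d$ and height at most $B$. An {\em integral form} is a homogeneous polynomial $G$ of positive degree with coefficients in $\Z$. We write $L(G)$ for the sum of the archimedean absolute values of its coefficients, and for $P=(x_0:\dots:x_M)\in\P^M(\C_v)$ we set
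\[
    |G|(P) = \frac{|G(x_0,\dots,x_M)|}{\max_i|x_i|^{\deg G}}.
\]

A rational map is a tuple $\Phi=(\Phi_0:\dots:\Phi_M)$ of forms of the same positive degree. It is defined at $P$ if the $\Phi_i$ do not all vanish there, and the notation $\Phi(P)$ presupposes this. If $\Phi$ has algebraic coefficients, then $h(\Phi(P))\leq \deg(\Phi_0)h(P)+O(1)$. An irreducible curve $Z\subset\P^M$ over $\Qb$ is {\em contracted} if $\Phi$ is generically defined and constant on $Z$. It is {\em periodic} if there are irreducible curves $Z=Z_0,Z_1,\dots,Z_k=Z$, with $k\geq 1$, such that $\Phi$ induces dominant rational maps $Z_j\dashrightarrow Z_{j+1}$.

\section{Auxiliary forms and plane projections}\label{sec:auxiliary}

This section contains four elementary lemmas. We include their proofs, since we need them with an explicit dependence on the parameters.

\subsection{The lemmas of Liouville and Siegel}

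\begin{lemma}\label{lemma:Liouville}
If $G$ is an integral form and $P\in\P^M(d,B)$ is not a zero of $G$, then
\[
    \log|G|(P)\geq -d\,\bigl(\log L(G)+B\deg G\bigr).
\]
\end{lemma}
\begin{proof}
At a place of $\Q(P)$, the analogue of $|G|(P)$ is at most $1$ if the place is finite, and at most $L(G)$ if it is infinite. By the product formula, the sum of the logarithms of these quantities, weighted by the local degrees, is $-[\Q(P):\Q]\,h(P)\deg G$. The claim follows by isolating the place induced by $\C_v$.
\end{proof}

From now on we put $\kappa=2M+4$.

\begin{lemma}\label{lemma:Siegel}
Let $m_1,\dots,m_n$ be integral forms of degree $D$ with $L(m_j)\leq e^{DB}$, and let $P_1,\dots,P_T\in\P^M(d,B)$. Assume that $T\geq1$ and $2dT\leq n\leq (D+1)^M$. Then there are integers $a_j$, not all zero, such that $\sum_j|a_j|\leq e^{\kappa DB}$ and $\sum_j a_jm_j$ vanishes at $P_1,\dots,P_T$.
\end{lemma}
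\begin{proof}
Put $H=e^{2DB}$ and $A=\lfloor 4nH\rfloor$. Fix one of the points $P$, choose its coordinates in $k=\Q(P)$, and let $\alpha_j=m_j(P)$. We claim that $\sum_j a_j\alpha_j$ takes at most $(4nAH)^d$ values as $(a_j)$ runs over $\{0,\dots,A\}^n$.

We may assume that the fractional ideal $\mathfrak a$ generated by the $\alpha_j$ is non-zero. For each embedding $\tau\colon k\to\C$ put $\rho_\tau=\max_j|\tau(\alpha_j)|$. The height of $(\alpha_1:\dots:\alpha_n)$ is at most $\log H$, so that $\prod_\tau\rho_\tau\leq H^{[k:\Q]}N\mathfrak a$. In Minkowski space, our values lie in a box whose $[k:\Q]$ real sides are the intervals $[-nA\rho_\tau,nA\rho_\tau]$. Cut each side into $\lceil 3nAH\rceil$ equal parts. Two values in the same cell differ by an element of $\mathfrak a$ whose norm is at most $(2\sqrt2/3)^{[k:\Q]}N\mathfrak a<N\mathfrak a$ in absolute value, hence they are equal. This proves the claim.

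Since $(A+1)^n\geq (A+1)^{2dT}>(4nAH)^{dT}$, two distinct vectors give the same values at all the points. Their difference satisfies $\sum_j|a_j|\leq 4n^2H\leq e^{\kappa DB}$.
\end{proof}

\subsection{Isolated points and plane projections}

The following statement is the zero-dimensional case of a theorem of Chardin and Philippon \cite[Corollaire 3]{CP}.

\begin{lemma}\label{lemma:isolated}
Let $W\subset\P^M$ be the zero set of a family of forms of degree at most $D$ over $\Qb$. Then the isolated points of $W$ impose independent conditions on forms of degree $MD$.
\end{lemma}
\begin{proof}
Let $\mathfrak b$ be the ideal sheaf generated by the forms, which we may assume non-zero, and let $\mathcal J$ be the multiplier ideal of $\mathfrak b^M$. The zero scheme of $\mathcal J$ is supported on $W$, and it contains every point of $W$ because $\mathfrak b^M$ has multiplicity at least $M$ there. The sheaf $\mathfrak b(D)$ is globally generated, so Nadel's vanishing theorem gives $H^1(\P^M,\mathcal J(\nu))=0$ for $\nu\geq MD-M$ (see \cite[Sections 9.3--9.5]{Lazarsfeld}). Forms of degree $MD$ therefore surject onto the sections over the zero scheme of $\mathcal J$. In particular they take arbitrary values at its isolated points.
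\end{proof}

\begin{lemma}\label{lemma:projection}
Let $Z_1,\dots,Z_k\subset\P^M$ be distinct irreducible curves over $\Qb$, with $k\geq2$ and $\sum_i\deg Z_i\leq E$. There are linear forms $\ell_0,\ell_1,\ell_2$, with coefficients in $\{0,\dots,4E^2\}$, such that $\ell=(\ell_0:\ell_1:\ell_2)$ is defined everywhere on the $Z_i$ and maps them onto $k$ distinct plane curves.
\end{lemma}
\begin{proof}
For each ordered pair $i\neq j$ choose $Q\in Z_i\setminus Z_j$, and evaluate the Chow form of $Z_j$ at the two linear forms
\[
    \ell_0(Q)\ell_1-\ell_1(Q)\ell_0,\qquad \ell_0(Q)\ell_2-\ell_2(Q)\ell_0 .
\]
The result is a polynomial of degree $4\deg Z_j$ in the coefficients of $\ell$, which vanishes exactly when these two forms have a common zero on $Z_j$. It is not the zero polynomial, since two general hyperplanes through $Q$ have no common point on $Z_j$. Where it does not vanish, $\ell$ is a morphism on $Z_j$, necessarily finite, and $\ell(Q)\notin\ell(Z_j)$. The product of these polynomials over all pairs has degree at most $4E^2$, so it cannot vanish on the whole grid in the statement.
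\end{proof}

\section{Rigid sets of algebraic points}\label{sec:rigid}

We now come to the core of the argument. After defining rigidity and checking it for analytic arcs, we show that the forms of low degree vanishing on a rigid set cut out at most one curve over $\Q$, together with finitely many points. We then let a rational map act on this picture.

\subsection{Rigidity of analytic arcs}

Given $B\geq 1$, define the {\em size} of a non-zero integral form by
\[
    \sigma(G)=\log L(G)+B\deg G .
\]

\begin{definition}\label{def:rigid}
Let $c\geq 1$ and $0<s\leq\infty$. A subset $\Sigma\subset\P^M(d,B)$ is {\em $c$-rigid up to size $s$} if every integral form $G$ with $\sigma(G)\leq s$ which vanishes at $c\,d\,\sigma(G)$ or more points of $\Sigma$ vanishes on all of $\Sigma$.
\end{definition}

Notice that this property is preserved if we increase $B$ and keep $\Sigma$ unchanged.

\begin{lemma}\label{lemma:arcs}
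Let $\Gamma$ be an analytic arc. There is a constant $c\geq 1$ such that, for all $d$ and $B$, every subset of $\Gamma\cap\P^M(d,B)$ is $c$-rigid up to size $\infty$.
\end{lemma}
\begin{proof}
Choose $A\geq1$ such that $\max_i|f_i|\leq A$ on $\Delta_R$ and $\max_i|f_i|\geq A^{-1}$ on $\Delta_1$. In the $p$-adic case the lower bound exists because the $f_i$ generate the unit ideal in the Tate algebra of $\Delta_1$. If $G$ vanishes at $m$ points of $\Gamma$, then $g=G(f_0,\dots,f_M)$ has at least $m$ zeros in $\Delta_1$. Schwarz's lemma gives
\[
    \sup_{\Delta_1}|g|\leq\theta^m\sup_{\Delta_R}|g|,
\]
with $\theta=1/R$ in the $p$-adic case and $\theta=2R/(1+R^2)<1$ in the complex case. Hence, for every $P\in\Gamma$,
\[
    \log|G|(P)\leq m\log\theta+\log L(G)+2\deg G\log A\leq m\log\theta+(1+2\log A)\,\sigma(G).
\]
If $c\log(1/\theta)>2+2\log A$ and $m\geq c\,d\,\sigma(G)$, the right hand side is smaller than $-d\,\sigma(G)$. By Lemma \ref{lemma:Liouville}, $G$ then vanishes on $\Gamma\cap\P^M(d,B)$.
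\end{proof}

\subsection{Forms vanishing on a rigid set}

Our first observation is that the Hilbert function of a rigid set grows at most linearly. We say that some forms of the same degree are {\em independent on $\Sigma$} if no non-trivial $\Q$-linear combination of them vanishes on $\Sigma$.

\begin{lemma}\label{lemma:Hilbert}
Let $\nu\geq1$, and suppose that $\Sigma\subset\P^M(d,B)$ is $c$-rigid up to size $(\kappa+1)\nu B$. Then fewer than $4c(\kappa+1)d^2\nu B$ monomials of degree $\nu$ can be independent on $\Sigma$.
\end{lemma}
\begin{proof}
Put $T=\lceil cd(\kappa+1)\nu B\rceil$, and suppose that $2dT$ monomials are independent on $\Sigma$. Each point imposes at most $d$ linear conditions over $\Q$, so $\#\Sigma\geq T$. Lemma \ref{lemma:Siegel} provides a non-trivial combination $G$ of these monomials which vanishes at $T$ points of $\Sigma$ and has $\sigma(G)\leq(\kappa+1)\nu B$. By rigidity $G$ vanishes on $\Sigma$, a contradiction.
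\end{proof}

For the rest of this paragraph we set
\begin{equation}\label{eq:D}
    D=\lceil 8c(\kappa+4)d^2B\rceil,
\end{equation}
and we assume that $\Sigma\subset\P^M(d,B)$ is $c$-rigid up to size $(\kappa+4)DB$ and that $\#\Sigma\geq D^2$.

\begin{lemma}\label{lemma:plane}
Let $\ell_0,\ell_1,\ell_2$ be integral linear forms with $L(\ell_i)\leq e^B$. There is a form $G\in\Z[Y_0,Y_1,Y_2]$ of degree at most $D$, irreducible over $\Q$, such that $G(\ell_0,\ell_1,\ell_2)$ vanishes on $\Sigma$.
\end{lemma}
\begin{proof}
Put $T=\lfloor D^2/4d\rfloor$. By \eqref{eq:D},
\begin{equation}\label{eq:T}
    T\geq D^2/8d\geq c\,d\,(\kappa+4)DB .
\end{equation}
There are $(D+1)(D+2)/2\geq 2dT$ monomials of degree $D$ in $\ell_0,\ell_1,\ell_2$. Applying Lemma \ref{lemma:Siegel} to them, we find a non-zero form $F\in\Z[Y_0,Y_1,Y_2]$ of degree $D$, with $L(F)\leq e^{\kappa DB}$, such that $F(\ell)$ vanishes at $T$ points of $\Sigma$.

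Write $F=a\prod_iG_i$, where $a\in\Z$ and the $G_i$ are irreducible integral forms of degrees $e_i$, possibly repeated. The Mahler measure $\mathcal M$ is multiplicative, and it satisfies $\mathcal M(F)\leq L(F)$ and $L(G_i)\leq4^{e_i}\mathcal M(G_i)$. The numbers $s_i=\log L(G_i)+2e_iB$ therefore satisfy
\[
    \sum_is_i\leq \kappa DB+D\log4+2DB\leq(\kappa+4)DB .
\]
Let $T_i$ be the number of zeros of $G_i(\ell)$ in $\Sigma$. Since $\sum_iT_i\geq T$, inequality \eqref{eq:T} shows that $T_i\geq c\,d\,s_i$ for some $i$. For this index, either $G_i(\ell)$ is the zero polynomial or $\sigma(G_i(\ell))\leq s_i$. In both cases $G_i(\ell)$ vanishes on $\Sigma$.
\end{proof}

\begin{proposition}\label{prop:baselocus}
Assume in addition that
\begin{equation}\label{eq:Blarge}
    4(M+1)D^{2M}\leq e^B .
\end{equation}
Let $I$ be the set of integral forms of degree at most $D$ vanishing on $\Sigma$, and let $V\subset\P^M$ be its zero set over $\Qb$. Then $\dim V\leq1$, and any two one-dimensional irreducible components of $V$ are Galois conjugate.
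\end{proposition}
\begin{proof}
Suppose that $V$ has a component $Y$ of dimension at least $2$. We can find three coordinates $x_i,x_j,x_k$ such that $x_j/x_i$ and $x_k/x_i$ are algebraically independent rational functions on $Y$. Lemma \ref{lemma:plane}, applied to these coordinates, gives an element of $I$ which does not vanish on $Y$. This is absurd, so $\dim V\leq 1$.

Let $Z_1,\dots,Z_k$ be the one-dimensional components, and assume $k\geq2$. By B\'ezout's theorem their degrees add up to at most $D^M$. Take $\ell$ as in Lemma \ref{lemma:projection}. Thanks to \eqref{eq:Blarge}, Lemma \ref{lemma:plane} applies to $\ell$ and gives a form $G$, irreducible over $\Q$, with $G(\ell)\in I$. Then $Z_i\mapsto\ell(Z_i)$ is an injective and Galois-equivariant map from $\{Z_1,\dots,Z_k\}$ to the set of geometric components of the curve $G=0$. The Galois group acts transitively on the latter set, hence also on the former.
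\end{proof}

\subsection{Rigid sets and rational maps}

\begin{proposition}\label{prop:core}
Let $X\subset\P^M$ be a closed subset and $\Phi$ a rational map, both defined over $\Q$, and let $c\geq1$. There is a constant $C=C(M,X,\Phi,c)$ with the following property. Suppose that $B\geq1+\log d$ and that $\Sigma\subset\P^M(d,B)$ is $c$-rigid up to size $Cd^2B^2$. Then, with at most $Cd^4B^2$ exceptions, the points of
\[
    S=\{P\in\Sigma\cap X:\ \Phi(P)\in\Sigma\}
\]
lie on the Galois conjugates of a single exceptional curve $Z\subset X$.
\end{proposition}
\begin{proof}
Since $B\geq 1+\log d$, we can multiply $B$ by a constant depending only on $M$ and $c$ so that \eqref{eq:Blarge} holds, with $D$ as in \eqref{eq:D}. We may also assume that $\#\Sigma\geq D^2$, because $D^2\ll d^4B^2$. If $C$ is large enough, Proposition \ref{prop:baselocus} applies. Let $I$ and $V$ be as in its statement, and put
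\[
    W=\{P\in X\cap V:\ G(\Phi_0,\dots,\Phi_M)\text{ vanishes at $P$ for all }G\in I\}.
\]
Then $S\subset W$. Moreover, $W$ is defined by forms of degree at most $\delta D$, where the integer $\delta$ depends only on $X$ and $\Phi$.

Let $S_0$ be the set of points of $S$ which are isolated in $W$, and put $\nu=M\delta D$. By Lemma \ref{lemma:isolated}, there are $\#S_0$ monomials of degree $\nu$ whose vectors of values on $S_0$ are linearly independent over $\Qb$. These monomials are in particular independent on $\Sigma$. As $(\kappa+1)\nu B\ll d^2B^2$, we can use Lemma \ref{lemma:Hilbert}, and we get
\[
    \#S_0\ll d^2\nu B\ll d^4B^2 .
\]

Now let $P\in S\setminus S_0$. It lies on an irreducible curve $Z\subset W$, which must be a component of $V$. All curves obtained in this way are conjugate, by Proposition \ref{prop:baselocus}. The map $\Phi$ is defined at $P$, hence generically on $Z$, and it sends $Z$ into $V$ by the definition of $W$. If $Z$ is not contracted, it is therefore mapped dominantly to one of its conjugates. In that case, since $\Phi$ is defined over $\Q$, it induces a Galois-equivariant self-map of the finite set of conjugates of $Z$. An equivariant self-map of a finite transitive set is a permutation, so $Z$ is periodic.
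\end{proof}

\begin{remark}\label{rmk:descent}
The restriction to $\Q$ is harmless. Let $K=\Q(\vartheta)$ have degree $r$, and consider the linear embedding
\[
    \iota\colon\P^M\longrightarrow\P^{r(M+1)-1},\qquad (x_i)_i\longmapsto(\vartheta^jx_i)_{0\leq j<r,\ 0\leq i\leq M}.
\]
It changes heights by $O(1)$, multiplies degrees by at most $r$, and sends analytic arcs to analytic arcs. The $r$ conjugates of $\iota(\P^M)$ are pairwise disjoint, and the stabilizer of $\iota(\P^M)$ is $\mathrm{Gal}(\Qb/K)$. If $X$ is defined over $K$, the union $X'$ of the conjugates of $\iota(X)$ is defined over $\Q$. Finally, every form of positive degree with coefficients in $K$ is the pullback under $\iota$ of a form with rational coefficients. Hence, for any rational map $\Phi$ over $K$, there is a rational map $\Phi'$ over $\Q$ such that $\Phi'\circ\iota=\iota\circ\Phi$ as tuples of forms.
\end{remark}

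\section{Orbits and their $p$-adic interpolation}\label{sec:padic}

An orbit of a ramified map need not lie on a $p$-adic analytic arc, but it approaches one exponentially fast. In this section we recall this fact, and check that it is enough to make long pieces of the orbit rigid.

\subsection{Approximate interpolation}

\begin{proposition}\label{prop:interpolation}
Let $X\subset\P^M$ be a reduced quasi-projective scheme over $\Q$, let $\Phi$ be an endomorphism of $X$, and let $x\in X(\Qb)$. There are an odd prime $p$, an embedding $\Q(x)\subset\Q_p$, and integers $a\geq0$ and $k\geq1$, such that the following holds for each $b\geq a$, with $y_n=\Phi^{b+kn}(x)$ and $R=p^{1/3}$. After a permutation of the coordinates, we have $y_n=(1:y_{n,1}:\dots:y_{n,M})$ with $y_{n,i}\in\Z_p$ for all $n\geq0$, and:
\begin{itemize}
    \item[i)] there is a rational map $\Psi$ over $\Q$ such that $\Psi(y_n)=y_{n+1}$ for all $n$;
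    \item[ii)] there are series $f_i\in\Z_p[[t]]$, convergent and bounded by $1$ on $\Delta_R$, such that $|y_{n,i}-f_i(n)|\leq p^{-n}$ for all $n$;
    \item[iii)] if $X$ is smooth and $\Phi$ is \'etale, one can arrange that $y_{n,i}=f_i(n)$ for all $n$.
\end{itemize}
\end{proposition}
\begin{proof}
Choose a large prime $p$ which splits completely in $\Q(x)$. Then $X$ and $\Phi$ extend to a quasi-projective scheme $\mathcal X$ over $\Z_{(p)}$ and an endomorphism of it, and $x\in\mathcal X(\Z_p)$. As $\mathcal X(\Z/p^2\Z)$ is finite, there are $a$ and $k_0$ such that $y=\Phi^b(x)$ is fixed by $\Phi^{k_0}$ modulo $p^2$ for all $b\geq a$. Let $k_1\geq 1$ be such that the $k_1$-th power of every square matrix of size at most $M$ over $\F_p$ is idempotent, and put $k=k_0k_1$.

Choose an affine chart containing the reduction $\bar y$ of $y$. Near $\bar y$, the map $\Phi^{k_0}$ is the restriction of a tuple $\psi$ of quotients of integral polynomials whose denominators do not vanish at $\bar y$. Homogenizing the iterate $\psi^{k_1}$ gives i). By Taylor's formula,
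\[
    \Theta(u)=p^{-1}\bigl(\psi^{k_1}(y+pu)-y\bigr)
\]
is a tuple of elements of the ring $\mathcal A=\Z_p\langle u_1,\dots,u_M\rangle$ of restricted power series, and its reduction modulo $p$ is an idempotent linear map.

Let $U$ be the operator $g\mapsto g\circ\Theta$ on $\mathcal A$. Then $U^2\equiv U\pmod p$. Iterating $Y\mapsto3Y^2-2Y^3$, starting from $U$, we obtain in the limit an idempotent operator $\pi\equiv U\pmod p$ which commutes with $U$. Both $(1-\pi)U$ and $\pi(U-1)$ are divisible by $p$. Consequently,
\begin{equation}\label{eq:Mahler}
    U^n\equiv\pi U^n=\sum_{j\geq0}\binom nj\pi(U-1)^j\pmod{p^n},
\end{equation}
and $\pi(U-1)^j$ is divisible by $p^j$. Apply \eqref{eq:Mahler} to the coordinate $y_{0,i}+pu_i$ and evaluate at $u=0$. The left hand side becomes $y_{n,i}$, and the right hand side becomes $f_i(n)$, where
\[
    f_i(t)=\sum_{j\geq 0} c_{ij}\binom tj,\qquad c_{ij}\in p^j\Z_p .
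\]
On $\Delta_R$ the $j$-th term is bounded by $(Rp^{1/(p-1)-1})^j\leq p^{-j/6}$. This proves ii).

In the situation of iii) we may assume that $\mathcal X$ is smooth and that $\Phi$ is \'etale on $\mathcal X$. We run the same argument using local parameters of $\mathcal X$ at $y$ in place of the ambient coordinates. The reduction of $\Theta$ is now invertible as well as idempotent. Hence $\pi=1$, and \eqref{eq:Mahler} is an equality.
\end{proof}

\subsection{Rigidity of orbits}

Keep the notation of Proposition \ref{prop:interpolation}, put $d=[\Q(x):\Q]$ and $c=1+2/\log R$, and assume that the points $y_n$ are distinct.

\begin{lemma}\label{lemma:orbitrigid}
Let $\lambda,s\geq1$, and let $\mathcal N$ be a set of integers $n\geq\tau:=4cds\lambda$ with $h(y_n)\leq B$. Suppose that $\ord_p(n-n')\leq\lambda$ for all distinct $n,n'\in\mathcal N$. Then $\{y_n:n\in\mathcal N\}\subset\P^M(d,B)$ is $c$-rigid up to size $s$.
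\end{lemma}
\begin{proof}
Let $G$ be an integral form of size $\sigma\leq s$ which vanishes at $y_{n_1},\dots,y_{n_m}$, where the $n_i\in\mathcal N$ are distinct and $m=\lceil cd\sigma\rceil\leq 2cds$. The series $g=G(1,f_1,\dots,f_M)$ is bounded by $1$ on $\Delta_R$, and $|g(n_i)|\leq p^{-\tau}$. Weierstrass division on $\Delta_R$ gives
\[
    g(t)=q(t)\prod_{i=1}^m(t-n_i)+r(t),
\]
where $|q|\leq R^{-m}$ on $\Delta_R$ and $r$ is the polynomial of degree less than $m$ which agrees with $g$ at the $n_i$. By Lagrange's formula, $|r|\leq p^{m\lambda-\tau}$ on $\Delta_1$. It follows that, for every $n\in\mathcal N$,
\[
    |G|(y_n)\leq\max\bigl(R^{-m},p^{m\lambda-\tau}\bigr)\leq e^{-2d\sigma}.
\]
Lemma \ref{lemma:Liouville} now shows that $G$ vanishes at $y_n$.
\end{proof}

\section{The counting theorems}\label{sec:counting}

We can now prove the results announced in the introduction. The general statement on analytic arcs is Theorem \ref{thm:main}. We specialize it to functional equations in Section \ref{sec:linearization}, and we count points in orbits in Section \ref{sec:orbits}.

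\subsection{Invariant analytic arcs}

\begin{theorem}\label{thm:main}
Let $X\subset\P^M$ be a closed subset and $\Phi$ a rational map, both defined over a number field $K$, and let $\Gamma\subset X(\C_v)$ be an analytic arc. There is a constant $C$ such that, for all $d\geq1$ and $B\geq1+\log d$, all but at most $Cd^4B^2$ points of
\[
    \{P\in\Gamma\cap\P^M(d,B):\ \Phi(P)\in\Gamma\}
\]
lie on the $K$-conjugates of a single exceptional curve $Z\subset X$, which may depend on $d$ and $B$.
\end{theorem}
\begin{proof}
Suppose first that $K=\Q$. Choose $B'$, with $B\leq B'\ll B$, such that $\Phi$ sends the points of $\P^M(d,B)$ at which it is defined into $\P^M(d,B')$. By Lemma \ref{lemma:arcs}, the set $\Sigma=\Gamma\cap\P^M(d,B')$ is $c$-rigid up to size $\infty$, with $c$ depending only on $\Gamma$. The set in the statement is contained in the set $S$ of Proposition \ref{prop:core}, and the result follows.

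In general, we apply this to $X'$, $\Phi'$ and $\iota(\Gamma)$, as in Remark \ref{rmk:descent}. An irreducible curve in $X'$ which meets $\iota(\Gamma)$ is contained in $\iota(X)$. If it is exceptional for $\Phi'$, it is therefore the image of a curve which is exceptional for $\Phi$. Two curves in $\iota(X)$ which are conjugate over $\Q$ are conjugate over $K$, and this completes the proof.
\end{proof}

When $\Phi$ maps the arc into itself, the exceptional curves can be dispensed with. This is the case for local stable curves of fixed points.

\begin{corollary}\label{cor:selfmap}
Let $\Gamma$ be an analytic arc which is not contained in an algebraic curve, and let $\Phi$ be a rational map over $\Qb$, defined on $\Gamma$, with $\Phi(\Gamma)\subset\Gamma$. Then, for $B\geq 1+\log d$, the number of points of $\Gamma\cap\P^M(d,B)$ with infinite orbit is $O(d^4B^2)$.
\end{corollary}
\begin{proof}
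A periodic curve through a point of $\Gamma$ with infinite orbit would contain infinitely many points of $\Gamma$, hence all of $\Gamma$. We may thus assume that the curve $Z$ of Theorem \ref{thm:main} is contracted, and that one of its conjugates contains a point of $\Gamma\cap\P^M(d,B)$ with infinite orbit. The conjugates of $Z$ are then sent to at most $d$ points. The analytic map $\Phi\circ\gamma$ is not constant, so its fibers in $\Delta_1$ have bounded cardinality. The conjugates of $Z$ therefore contribute $O(d)$ points.
\end{proof}

\subsection{Linearizing maps}\label{sec:linearization}

We regard $\P^1\times\P^1$ as a quadric in $\P^3$, so that $h(z,w)=h(z)+h(w)$.

\begin{corollary}\label{cor:linearization}
Let $\varphi_1,\varphi_2\in\Qb(z)$ be non-constant rational functions of different degrees. Let $f$ be a non-constant meromorphic function on a connected open set $\mathcal U\subsetneq\P^1(\C)$, and let $\mathcal K\subset\mathcal U$ be a compact set such that $\varphi_1(\mathcal K)\subset\mathcal U$ and
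\[
    f(\varphi_1(z))=\varphi_2(f(z))\qquad\text{for all }z\in\mathcal K .
\]
Then, for $B\geq1+\log d$, the number of $z\in\mathcal K$ such that $(z,f(z))$ is algebraic of degree at most $d$ and height at most $B$ is $O(d^4B^2)$.
\end{corollary}
\begin{proof}
The universal cover of $\mathcal U$ is a disc or the plane, so the graph of $f$ over $\mathcal K\cup\varphi_1(\mathcal K)$ is contained in an analytic arc $\Gamma\subset X=\P^1\times\P^1$. The morphism $(\varphi_1,\varphi_2)$ is given by bihomogeneous forms. Multiplying them by a power of one variable, we can balance their bidegree. This represents the morphism by a rational map $\Phi$ of $\P^3$ which is defined on $X$ away from one fiber.

The morphism is finite, so it contracts no curve. If a curve $Z$ of period $k$ dominated both factors, the induced self-map of $Z$ would have degree $(\deg\varphi_1)^k$ and also degree $(\deg\varphi_2)^k$, which is impossible. Every exceptional curve in $X$ is thus a horizontal or vertical fiber. A fiber through a point of degree at most $d$ has at most $d$ conjugates. Since $f$ is not constant, every fiber meets the graph over $\mathcal K$ in a bounded number of points. We conclude by Theorem \ref{thm:main}.
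\end{proof}

\begin{remark}
Let $\varphi\in\Qb(z)$ have degree at least $2$. The pair $(\lambda z,\varphi)$ gives equation \eqref{eq:Schroeder}, and hence covers the Poincar\'e functions of $\varphi$ and the linearizations of its Siegel discs. The pair $(\varphi,\lambda z)$ covers its Koenigs functions, and the pair $(\varphi,z+1)$ covers its Fatou coordinates. Any normalization is allowed, since nothing has been assumed about the Taylor coefficients of $f$.
\end{remark}

\subsection{Points of bounded height in an orbit}\label{sec:orbits}

\begin{theorem}\label{thm:orbits}
Let $X\subset\P^M$ be a quasi-projective variety over $\Qb$, let $\Phi\colon X\to X$ be a morphism, and let $x\in X(\Qb)$ be a point whose orbit has Zariski closure of dimension at least $2$. Then, for $B\geq2$,
\[
    \#\{n\geq0:\ h(\Phi^n(x))\leq B\}\ll B^2\log B .
\]
If $X$ is smooth and $\Phi$ is \'etale, this number is $O(B^2)$.
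\end{theorem}
\begin{proof}
Choose a number field over which $X$, $\Phi$ and $x$ are defined. As in Remark \ref{rmk:descent}, we replace $X$ by the disjoint union of the conjugates of $\iota(X)$, and $\Phi$ by the union of its conjugates. Proposition \ref{prop:interpolation} then applies, and it suffices to treat each of the sequences $y_n=\Phi^{b+kn}(x)$ with $a\leq b<a+k$. The points $y_n$ are distinct. No tail of this sequence lies in a finite union of curves, since otherwise, applying $\Phi,\dots,\Phi^{k-1}$, the same would be true of the whole orbit.

Let $\Psi$ and $d$ be as in Section \ref{sec:padic}. We may assume that $B$ is large. Choose $B'$, with $B\leq B'\ll B$, such that $h(y_n)\leq B$ implies $h(y_{n+1})\leq B'$. For an interval $J\subset[0,\infty)$, put
\[
    \Sigma_J=\{y_n:\ n\in J,\ h(y_n)\leq B'\}\subset\P^M(d,B').
\]
Given $c\geq 1$, let $s=Cd^2B'^2\ll B^2$, where $C\geq1$ is the constant of Proposition \ref{prop:core} for $\P^M$, $\Psi$ and $c$. We claim that, if $\Sigma_J$ is $c$-rigid up to size $s$, then
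\begin{equation}\label{eq:interval}
    \#\{n\in J:\ h(y_n)\leq B\}\ll B^2 .
\end{equation}
Indeed, with at most one exception, these points $y_n$ satisfy $\Psi(y_n)\in\Sigma_J$. All but $O(B^2)$ of them therefore lie on the conjugates of an exceptional curve $Z$. If any of them does, then $Z$ is not periodic, as a tail of the sequence would otherwise lie on finitely many curves. So $Z$ is contracted, and the points $y_{n+1}$ corresponding to those $y_n$ are all conjugate. There are at most $d$ of them, and \eqref{eq:interval} follows.

In the \'etale case all the $y_n$ lie on an analytic arc. By Lemma \ref{lemma:arcs} we may take $J=[0,\infty)$, and we are done.

In the general case we take $c$ as in Lemma \ref{lemma:orbitrigid}, and apply that lemma to two intervals. Let $y_n\neq y_{n'}$ have height at most $B'$. One of the differences $y_{n,i}-y_{n',i}$ is a non-zero element of $\Q(x)$ of height at most $2B'+\log2$, so its $p$-adic valuation is at most $\lambda_1=3dB'$. By Proposition \ref{prop:interpolation}, this valuation is at least $\min(n,n',\ord_p(n-n'))$. If $n,n'\geq\tau_1:=4cds\lambda_1$, we deduce that $\ord_p(n-n')\leq\lambda_1$. Hence \eqref{eq:interval} holds for $J=[\tau_1,\infty)$.

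Two distinct integers in $[0,\tau_1]$ satisfy $\ord_p(n-n')\leq\lambda_2:=\log\tau_1$. Hence \eqref{eq:interval} also holds for $J=[\tau_2,\tau_1]$, where $\tau_2=4cds\lambda_2$. Since $\tau_1\ll B^3$, the number of remaining indices is $O(\tau_2)=O(B^2\log B)$.
\end{proof}

\begin{corollary}
Under the hypotheses of Theorem \ref{thm:orbits}, the number of integers $2\leq n\leq T$ such that $h(\Phi^n(x))<\sqrt n/\log n$ is $O(T/\log T)$.
\end{corollary}
\begin{proof}
For large $T$, apply the theorem with $B=\sqrt T/\log T$.
\end{proof}

\begin{remark}
The hypothesis on the dimension is necessary: the orbit of $0$ under $z\mapsto z+1$ has about $e^B$ points of height at most $B$. On the other hand, the orbit of $(1,1)$ under $(z,w)\mapsto(2z,3w)$ is Zariski dense in the plane and has about $B/\log3$ such points. The optimal exponent of $B$ in Theorem \ref{thm:orbits} therefore lies between $1$ and $2$.
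\end{remark}

The logarithmic lower bounds of \cite{BHS} hold for rational self-maps, whereas Theorem \ref{thm:orbits} is proved only for morphisms. This assumption enters through Proposition \ref{prop:interpolation}, where we need a prime modulo which the orbit avoids the indeterminacy locus. We do not know whether the theorem remains true for an orbit admitting no such prime.

\begin{thebibliography}{BGT16}

\bibitem[BGS21]{BGS} J. P. Bell, D. Ghioca and M. Satriano, {\em Dynamical uniform bounds for fibers and a gap conjecture}, Int. Math. Res. Not. IMRN (2021).

\bibitem[BGT10]{BGT} J. P. Bell, D. Ghioca and T. J. Tucker, {\em The dynamical Mordell--Lang problem for \'etale maps}, Amer. J. Math. {\bf 132} (2010).

\bibitem[BGT16]{BGTbook} J. P. Bell, D. Ghioca and T. J. Tucker, {\em The dynamical Mordell--Lang conjecture}, Mathematical Surveys and Monographs {\bf 210}, American Mathematical Society, 2016.

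\bibitem[BHS20]{BHS} J. P. Bell, F. Hu and M. Satriano, {\em Height gap conjectures, $D$-finiteness, and a weak dynamical Mordell--Lang conjecture}, Math. Ann. {\bf 378} (2020).

\bibitem[Bes14]{Besson} E. Besson, {\em Points rationnels de la fonction Gamma d'Euler}, Arch. Math. {\bf 103} (2014).

\bibitem[Bin22]{Binyamini} G. Binyamini, {\em Point counting for foliations over number fields}, Forum Math. Pi {\bf 10} (2022).

\bibitem[BNZ24]{BNZ} G. Binyamini, D. Novikov and B. Zak, {\em Wilkie's conjecture for Pfaffian structures}, Ann. of Math. {\bf 199} (2024).

\bibitem[BP89]{BP} E. Bombieri and J. Pila, {\em The number of integral points on arcs and ovals}, Duke Math. J. {\bf 59} (1989).

\bibitem[BJ15]{BJ} G. Boxall and G. Jones, {\em Rational values of entire functions of finite order}, Int. Math. Res. Not. IMRN (2015).

\bibitem[BJS22]{BJS} G. Boxall, G. Jones and H. Schmidt, {\em Rational values of transcendental functions and arithmetic dynamics}, J. Eur. Math. Soc. {\bf 24} (2022).

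\bibitem[CP99]{CP} M. Chardin and P. Philippon, {\em R\'egularit\'e et interpolation}, J. Algebraic Geom. {\bf 8} (1999); erratum, {\bf 11} (2002).

\bibitem[Gel60]{Gelfond} A. O. Gelfond, {\em Transcendental and algebraic numbers}, Dover, 1960.

\bibitem[Laz04]{Lazarsfeld} R. Lazarsfeld, {\em Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Mas11]{Masser} D. Masser, {\em Rational values of the Riemann zeta function}, J. Number Theory {\bf 131} (2011).

\bibitem[MW81]{MW} D. Masser and G. W\"ustholz, {\em Zero estimates on group varieties I}, Invent. Math. {\bf 64} (1981).

\bibitem[PW06]{PW} J. Pila and A. J. Wilkie, {\em The rational points of a definable set}, Duke Math. J. {\bf 133} (2006).

\bibitem[Poo14]{Poonen} B. Poonen, {\em $p$-adic interpolation of iterates}, Bull. Lond. Math. Soc. {\bf 46} (2014).

\bibitem[Sur06]{Surroca} A. Surroca, {\em Valeurs alg\'ebriques de fonctions transcendantes}, Int. Math. Res. Not. (2006).

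\end{thebibliography}

\end{document}
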